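\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\jj}{\mathbf{j}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Asymptotic velocities for NLS]{Asymptotic velocities and weak soliton
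resolution for general nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonlinear Schr\"odinger equations with a general nonlinearity, at least
mass-critical and energy-subcritical, in any space dimension, and equations of
cubic-quintic type in dimension $3$. We prove that a solution which is bounded in $H^1$
is asymptotically the sum of a linear solution and of finitely many components, each
travelling at a constant velocity. On time average, the kinetic energy of each component
in its rest frame lies in a bounded number of balls. No symmetry, decay or smallness is
assumed. Decompositions of this kind were known for nonradial solutions in dimension
at least $5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{General setting}
We study the large time behaviour of the solutions of
\begin{equation}\label{NLS}
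i\partial_tu+\Delta u=g(u),\qquad x\in\R^d,\quad d\geq1,
\end{equation}
that are global for positive times and satisfy
\begin{equation}\label{bound}
\sup_{t\geq0}\|u(t)\|_{H^1}\leq A.
\end{equation}
Solutions are those of the local Cauchy theory: they are continuous with values in $H^1$,
and $u$, $\nabla u$ belong to the Strichartz spaces locally in time (see \cite{Ca}).

\begin{assumption}\label{A:g}
The function $g\in C^1(\C,\C)$ has the form $g(z)=G'(|z|^2)z$, where
$G\in C^1([0,\infty),\R)$ and $G(0)=0$, and
$$|g(z)|+|z|\,|Dg(z)|\lesssim |z|^{p_1+1}+|z|^{p_0+1}.$$
Letting $\Pi(z)=G'(|z|^2)|z|^2-G(|z|^2)$, one of the following holds:
\begin{itemize}
\item[(A)] $\frac4d\leq p_1\leq p_0$ and $(d-2)p_0<4$;
\item[(B)] $d=3$, $p_1=2$, $p_0=4$ and $\Pi(z)\geq -C|z|^4$.
\end{itemize}
\end{assumption}
There is no sign condition in case (A), which contains the focusing cubic equation in
dimensions $2$ and $3$. Case (B) allows a defocusing energy-critical term. We denote the
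mass, the momentum and the virial functional by
$$M(u)=\int|u|^2,\qquad P(u)=\Im\int\overline u\,\nabla u,\qquad
\Phi(u)=\int|\nabla u|^2+\frac d2\int\Pi(u).$$

The soliton resolution conjecture predicts that a solution satisfying \eqref{bound}
splits into a linear wave and finitely many solitary waves (see \cite{So,Ta07}). It
contains the following question, which does not require any knowledge of the solitary
waves: \emph{does the part of $u$ that fails to scatter travel with finitely many
asymptotic velocities?} To our knowledge, this question was open for general nonradial
solutions in dimensions $d\leq4$. We answer it in all dimensions.

\subsection{Resolution into radiation and travelling components}
We fix $\chi\in C_0^\infty(\R^d)$ with $0\leq\chi\leq1$, $\chi(x)=1$ for $|x|\leq1$ and
$\chi(x)=0$ for $|x|\geq2$. For $v\in\R^d$, the Galilean transform
$$u^v(t,x)=e^{-i\left(\frac{v\cdot x}{2}+\frac{|v|^2t}{4}\right)}u(t,x+vt)$$
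is again a solution of \eqref{NLS}.

\begin{theorem}\label{T:main}
Let $g$ satisfy Assumption \ref{A:g} and let $A>0$. There exists $m_*=m_*(d,g,A)>0$ with
the following property. Let $u$ be a solution of \eqref{NLS} that satisfies \eqref{bound}.
Then there exist $u_+\in H^1$, an integer $J\geq0$, distinct velocities
$v_1,\ldots,v_J\in\R^d$, masses $m_1,\ldots,m_J\geq m_*$ and a positive function $\delta$
with $\delta(t)\to0$, $t\delta(t)\to\infty$, such that, letting
\begin{equation}\label{def_w}
w_j(t,x)=\chi\Big(\frac{x}{t\delta(t)}\Big)u^{v_j}(t,x),
\end{equation}
one has
\begin{equation}\label{decomp}
u(t,x)=e^{it\Delta}u_+(x)+\sum_{j=1}^Je^{i\left(\frac{v_j\cdot x}{2}-\frac{|v_j|^2t}{4}\right)}
w_j(t,x-v_jt)+\RR(t,x),
\end{equation}
where $\lim_{t\to\infty}\|\RR(t)\|_{H^\sigma}=0$ for all $\sigma\in[0,1)$. Furthermore
$$\lim_{t\to\infty}M(w_j(t))=m_j,\qquad \lim_{t\to\infty}P(w_j(t))=0,\qquad
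M(u)=M(u_+)+\sum_{j=1}^Jm_j.$$
\end{theorem}
All the limits are full limits, and not limits along a sequence of times. If
$G(s)\geq-Cs$, the bound \eqref{bound} follows from the conservation laws. For the
cubic-quintic equation, global existence in $H^1$ is classical if $d=2$, and is proved in
\cite{Zh} (see also \cite{TVZ,DP}) if $d=3$. Thus:

\begin{corollary}\label{C:CQ}
Let $d\in\{2,3\}$ and $g(u)=-|u|^2u+|u|^4u$. The decomposition \eqref{decomp} holds for
every initial data in $H^1(\R^d)$.
\end{corollary}

\subsection{Structure of the components}
By definition, $w_j$ is supported in a region $|x|\leq o(t)$. On time average it is much
better localized, and it satisfies the virial identity of a standing wave.

\begin{theorem}\label{T:structure}
There exist $L$ and $C$, depending only on $d,g,A$, such that each component $w_j$ of
Theorem \ref{T:main} has the following properties.
\begin{itemize}
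\item[(i)] $\displaystyle\lim_{T\to\infty}\frac1T\int_1^T\Phi(w_j(t))\,dt=0$.
\item[(ii)] For all $R\geq1$, there exist sets $Z(t)\subset\R^d$ of at most $L$ points,
piecewise constant in $t$, such that
$$\limsup_{T\to\infty}\frac1T\int_1^T\int_{\dist(x,Z(t))\geq R}|\nabla w_j(t,x)|^2\,dx\,dt
\leq\frac CR.$$
\end{itemize}
\end{theorem}

\begin{remark}
We do not prove that $w_j$ converges to a sum of solitary waves. We also do not exclude
that a part of its mass spreads slowly, with vanishing kinetic energy. Finally, we do not
know if one can take $\sigma=1$ in general. One can if $d\geq5$ and $g(u)=\pm|u|^pu$,
$\frac4d<p<\frac4{d-2}$. In this case, by \cite{Ta07}, $u(t)-e^{it\Delta}u_+$ approaches
sums of boundedly many translates of elements of a compact subset of $H^1$. Its high
frequencies, and thus those of $\RR(t)$, are uniformly small in $H^1$ for large $t$.
\end{remark}

Our results are related to the rigidity argument of Duyckaerts and Phan \cite[Section 5]{DP}.
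For a solution whose trajectory is compact up to translations, they show that the center
follows the line $x=2tP(u)/M(u)$, and they localize the virial identity around this moving
point. Theorem \ref{T:main} and Theorem \ref{T:structure} (i) extend their two conclusions
to solutions with no compactness.

In our setting no line is given in advance. We localize the virial identity around a
moving hyperplane $e\cdot x=ct$, that we call a wall. The function
$t\mapsto\int(e\cdot x-ct)_+|u|^2$ is convex, up to a nonlinear term carried by the wall.
We let the solution choose the wall, by maximizing this function over $c$ with a quadratic
penalization. A maximum of convex functions is convex, and the second order condition at
the maximum says that \emph{there is little mass near the selected wall}. The nonlinear
term is then controlled by a local version of the small mass scattering results of
\cite{TVZ,DP}, and it is integrable in time. This proves that the distribution of $x/t$
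under $|u|^2dx$ has a limit. The velocities $v_j$ are the atoms of this limit.

\subsection{Previous works}
For radial solutions of the focusing cubic equation in dimension $3$, Tao \cite{Ta04}
obtained a decomposition into a linear wave and a weakly bound state. Liu and Soffer
\cite{LS} and Soffer and Wu \cite{SW} treat general interactions, and prove that the
remainder is weakly localized when the solution is radial or the interaction is localized
in space. In these situations the only velocity is $0$.

Without symmetry, Tao \cite{Ta07} constructed an attractor which is compact up to finitely
many translations, for $d\geq5$. The restriction on the dimension comes from a double
Duhamel integral. The closest result to ours is due to Jia \cite{Ji}. Using Tao's
attractor, Jia proves for $d\geq5$ and $g(u)=-|u|^{4/(d-1)}u$ that bounded solutions
scatter in $H^1$ outside of finitely many directions, whose number is bounded in terms of
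the ground state. The extension to other intercritical powers is left open in \cite{Ji},
where it is noted that the mass-critical and energy-critical cases need a new ingredient.
Theorem \ref{T:main} covers all dimensions, all intercritical powers, the mass-critical
power and the energy-critical case (B). It does not use any attractor. The rate in
Theorem \ref{T:structure} (ii) seems to be new also for $d\geq5$. The related problem of
the decomposition of the mass at a finite blow-up time, for the mass-critical equation, is
the subject of \cite{MD}.

We borrow several tools from the linear $N$-body problem. Propagation estimates and phase
space cutoffs go back to Sigal and Soffer \cite{SS}. Convex weights that are flat where
the interactions take place, and are built as a maximum, are due to Graf \cite{Gr}; see
\cite{DG} for their use in the construction of the asymptotic velocity. In these works the
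interaction region is known, whereas here it is determined by the solution. Virial weights
that depend on the mass density are also used, in a different way, in \cite{SZ}.

\subsection{Outline}
Section \ref{S:prelim} contains the virial identities and the space-time estimates in
regions of small mass. In Section \ref{S:velocity} we prove that the velocity distribution
converges. In Section \ref{S:cones} we prove scattering away from its heavy atoms. We
deduce Theorem \ref{T:main} and Theorem \ref{T:structure} (i) in Section \ref{S:decomp}.
Section \ref{S:morawetz} is devoted to a Morawetz estimate that gives Theorem
\ref{T:structure} (ii).

\section{Preliminaries and small mass estimates}\label{S:prelim}
From now on, $g$ satisfies Assumption \ref{A:g} and $u$ is a solution of \eqref{NLS} that
satisfies \eqref{bound}. Unless otherwise stated, constants depend only on $d,g,A$.

\subsection{Notations and linear estimates}
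For $\Omega\subset\R^d$ we let $\Omega^R=\{x:\dist(x,\Omega)<R\}$,
$t\Omega=\{x:x/t\in\Omega\}$ and $\|f\|^2_{H^1(\Omega)}=\int_\Omega|f|^2+|\nabla f|^2$.
If $S$ is a real symmetric matrix and $U$ a complex vector, we write
$S[U]=\sum S_{kl}\Re(\overline{U_k}U_l)$. We let $\Pi_-=\max(-\Pi,0)$, and note that
$|\Pi(z)|\lesssim|z|^{p_1+2}+|z|^{p_0+2}$. We denote
$$\rho=|u|^2,\qquad \jj=2\Im(\overline u\nabla u),\qquad \LL=-2i\nabla-\frac xt,$$
and we define the velocity distribution $\mu_t$, $t>0$, by
$\int\psi\,d\mu_t=\int\psi(x/t)\rho(t,x)\,dx$.

Since $|\LL f|=2|\nabla(e^{-i|x|^2/4t}f)|$, we have $|\nabla|f||\leq\frac12|\LL f|$.
Let $K$ be a compact subset of an open set $K'$. Apply the Gagliardo--Nirenberg inequality
to $|\psi(x/t)u|$, where $\psi\in C_0^\infty(K')$ equals $1$ on $K$. Since $dp_1/2\geq2$,
we obtain
\begin{equation}\label{GN}
\int_{tK}|u|^{p_1+2}+|u|^{p_0+2}\lesssim_{K,K'}\|\LL u\|^2_{L^2(tK')}+t^{-2},\qquad t\geq1.
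\end{equation}

A pair $(a,b)\in[2,\infty]^2$ is admissible if $\frac2a+\frac db=\frac d2$ and
$(a,b,d)\neq(2,\infty,2)$. We use three classical results.
\begin{itemize}
\item The Strichartz estimates \cite{KT}: for admissible pairs $(a,b)$,
$(\tilde a,\tilde b)$ and $t_0\in I$,
$\|f\|_{L^a(I,L^b)}\lesssim\|f(t_0)\|_{L^2}
+\|(i\partial_t+\Delta)f\|_{L^{\tilde a'}(I,L^{\tilde b'})}$.
\item The Christ--Kiselev lemma \cite{CK}: if $F\mapsto\int K(t,s)F(s)ds$ is bounded from
$L^2(I,X)$ to $L^a(I,Y)$, with $a>2$ and $X,Y$ Banach spaces, then so is
$F\mapsto\int_{s<t}K(t,s)F(s)ds$, with a comparable bound.
\item The free asymptotics (see \cite{DG}): if $\phi\in L^2$ and $\psi$ is bounded and
continuous,
\begin{equation}\label{free}
\lim_{t\to\infty}\big\|\psi(x/t)e^{it\Delta}\phi-e^{it\Delta}\psi(-2i\nabla)\phi\big\|_{L^2}=0.
\end{equation}
\end{itemize}

Given an increasing sequence $(t_k)$, we denote by $\omega_k$ the continuous function,
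affine between consecutive nodes, that equals $1$ at $t_k$ and $0$ at the other nodes. We
let $D_kF=\frac{F(t_{k+1})-F(t_k)}{t_{k+1}-t_k}$. For $f\in C^2$ one has
$D_kf-D_{k-1}f=\int\omega_kf''$. Thus
\begin{equation}\label{hat}
F\geq f\text{ and }F(t_k)=f(t_k)\quad\Longrightarrow\quad
D_kF-D_{k-1}F\geq\int\omega_kf''\,dt.
\end{equation}

\subsection{Virial identities}
We recall the local conservation laws
\begin{gather*}
\partial_t\rho+\operatorname{div}\jj=0,\\
\partial_t\jj_k+4\sum_l\partial_l\Re(\partial_k\overline u\,\partial_lu)
+\partial_k\big(2\Pi(u)-\Delta\rho\big)=0.
\end{gather*}
Let $\Psi(t,x)$ be a smooth real function whose derivatives of order $1$ to $4$ are
bounded, locally in time, and
$$W_\Psi(t)=\int\partial_t\Psi\,\rho+\nabla\Psi\cdot\jj\,dx.$$
If $\Psi$ is also bounded, $W_\Psi=\frac d{dt}\int\Psi\rho$. In any case $W_\Psi$ is $C^1$
and, denoting by $D^2$ the Hessian in $(t,x)$,
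\begin{equation}\label{virial}
W_\Psi'=\int D^2\Psi\big[(u,-2i\nabla u)\big]+2\Delta\Psi\,\Pi(u)-\Delta^2\Psi\,\rho\,dx.
\end{equation}
For $\Psi=t\psi(x/t)$, evaluating $\psi$ and its derivatives at $y=x/t$, this reads
\begin{gather}
\label{W_hom}
W_\Psi=\int(\psi-y\cdot\nabla\psi)\rho+\nabla\psi\cdot\jj\,dx,\\
\label{virial_hom}
tW_\Psi'=\int\nabla^2\psi[\LL u]+2\Delta\psi\,\Pi(u)-t^{-2}\Delta^2\psi\,\rho\,dx.
\end{gather}

If $\psi$ is bounded and Lipschitz, the conservation law for $\rho$ gives
$\big|\frac d{dt}\|\psi u\|_{L^2}\big|\leq2A\|\nabla\psi\|_{L^\infty}$. Hence
\begin{equation}\label{speed}
\|u(t)\|_{L^2(\Omega)}\leq\|u(t')\|_{L^2(\Omega^R)}+\frac{2A|t-t'|}{R}.
\end{equation}
Taking $t'=0$, $\Omega=\{|x|\geq Vt\}$ and $R=Vt/2$, we obtain
\begin{equation}\label{tight}
\limsup_{t\to\infty}\mu_t(\{|y|\geq V\})\leq\frac{16A^2}{V^2}.
\end{equation}

\subsection{Space-time bounds in regions of small mass}
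In this subsection we prove:

\begin{proposition}\label{P:small}
If $m_*>0$ is small enough, there exists $\kappa\in(0,1]$ with the following property. Let
$R\geq1$, $\Omega\subset\R^d$ be measurable, and $I$ be a compact interval with
$0<|I|\leq\kappa R$. Assume that $\|u(t_0)\|^2_{L^2(\Omega^{3R})}\leq m_*$ for some
$t_0\in I$. Let $\omega:I\to[0,1]$ be Lipschitz, equal to $0$ at the endpoints, with
$|\omega'|\leq3/|I|$. Then
$$\int_I\omega(t)\int_\Omega\Pi_-(u)\,dx\,dt\lesssim
\frac1{|I|}\int_I\|u(t)\|^2_{H^1(\Omega^{3R})}\,dt.$$
\end{proposition}
We will require one more smallness condition on $m_*$, in Lemma \ref{L:global}. It also
depends only on $d,g,A$. We need one lemma for each case of Assumption \ref{A:g}.

\begin{lemma}\label{L:Holder}
Assume {\rm(A)}. There exist an admissible pair $(a,b)$ with $2<a<b$ and $H^1\subset L^b$,
and a nondecreasing function $\eps$ with $\lim_{m\to0}\eps(m)=0$, such that if
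$\|f\|_{H^1}\leq A$ and $\|f\|^2_{L^2(\Omega)}\leq m$, then
\begin{gather*}
\big\|G'(|f|^2)\big\|_{L^{\frac b{b-2}}(\Omega)}\leq\eps(m)\|f\|_{L^b(\Omega)}^{a-2},\\
\|g(f)\|_{L^{b'}(\Omega)}\leq\eps(m)\|f\|^{a-1}_{L^b(\Omega)},\qquad
\|\Pi(f)\|_{L^1(\Omega)}\leq\eps(m)\|f\|^a_{L^b(\Omega)}.
\end{gather*}
\end{lemma}
\begin{proof}
Take $a=5$ if $d=1$, $a=3$ if $d=2$, and $a>2$ close to $2$ if $d\geq3$, so that
$1-\frac ab=\frac12(2+\frac4d-a)>0$. For $p\in\{p_0,p_1\}$, let
$$q=\frac{2(p+2-a)}{2+\frac4d-a}.$$
Then $q\geq2$. If $d\geq3$, $q$ is close to $\frac{dp}2$, and thus $q<\frac{2d}{d-2}$.
By interpolation, $\|f\|_{L^q(\Omega)}$ is bounded by a positive power of $m$. Since
$1-\frac2b=\frac{a-2}b+\frac{p+2-a}q$, H\"older's inequality gives
$$\big\||f|^p\big\|_{L^{\frac b{b-2}}(\Omega)}\leq
\|f\|_{L^q(\Omega)}^{p+2-a}\|f\|_{L^b(\Omega)}^{a-2}.$$
The three estimates follow, using H\"older's inequality again for the last two.
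\end{proof}

The second lemma is a local form of the interaction Morawetz estimate of \cite{CKSTT}.
As in \cite{TVZ}, the focusing term is absorbed thanks to the smallness of the mass.

\begin{lemma}\label{L:interaction}
Assume {\rm(B)}, and that $m_*$ is small enough.
\begin{itemize}
\item[(i)] Let $R\geq1$, $|I|\leq R$ and $\omega$ be as in Proposition \ref{P:small}. If
$\|u(t)\|^2_{L^2(B(x_0,2R))}\leq4m_*$ for all $t\in I$, then
$$\int_I\omega\int_{B(x_0,R/2)}|u|^4\lesssim\frac1{|I|}\int_I\|u\|^2_{H^1(B(x_0,2R))}.$$
\item[(ii)] Let $T_0\geq1$, $r>0$ and $\ell(t)=\|\LL u\|_{L^2(tB(v,4r))}+t^{-1}$. If
$\mu_t(B(v,4r))\leq4m_*$ for $t\geq T_0$ and $\int_{T_0}^\infty\ell^2\frac{dt}t<\infty$,
then $\int_{T_0}^\infty\int_{tB(v,r)}|u|^4<\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (i), let $\chi_*=\chi(2(x-x_0)/R)$ and $\NN=\|u\|^2_{H^1(B(x_0,2R))}$. In case
(ii), let $\chi_*=\chi((x/t-v)/r)$, $R=rt$ and $\NN=\ell^2$; the constants in front of
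$\NN$ may then depend on $v$ and $r$. Let $S$ be the support of $\chi_*(t)$. By the Hardy
and Sobolev inequalities, applied to $|u|$ multiplied by a cutoff equal to $1$ on $S$,
\begin{equation}\label{Hardy}
\sup_{x'}\int_S\frac{\rho(x)}{|x-x'|^2}\,dx+\int_S|u|^4+|u|^6\lesssim\NN.
\end{equation}

The function $\mathbf u=u(t,x)u(t,x')$ solves a Schr\"odinger equation on $\R^6$. Let
$\Psi=|x-x'|\chi_*(t,x)\chi_*(t,x')$ and $W=\frac d{dt}\iint\Psi|\mathbf u|^2$. The
analogue of \eqref{virial} is
$$W'=\iint D^2\Psi\big[(\mathbf u,-2i\nabla\mathbf u)\big]
+4\Delta_x\Psi\,\Pi(u(x))\rho(x')-(\Delta_x+\Delta_{x'})^2\Psi\,|\mathbf u|^2.$$
To justify what follows, one replaces $|x-x'|$ by $(\eta^2R^2+|x-x'|^2)^{1/2}$ and lets
$\eta\to0$ after integration in time.

Since $|x-x'|$ is convex, the first integrand is bounded from below on $S\times S$ by
$-CR^{-1}|\nabla\mathbf u|^2$ in case (i). In case (ii), $\Psi$ is homogeneous of degree
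$1$ and, as in \eqref{virial_hom}, the lower bound is
$-Ct^{-1}\big(|\LL u(x)|^2\rho(x')+\rho(x)|\LL u(x')|^2\big)$. In both cases the first
term is at least $-CR^{-1}\NN$.

Next, on $S\times S$,
\begin{gather*}
-(\Delta_x+\Delta_{x'})^2\Psi=32\pi\chi_*^2\,\delta_{x=x'}+O\big(R^{-1}|x-x'|^{-2}\big),\\
\Delta_x\Psi=\frac{2\chi_*(x)^2}{|x-x'|}+O(R^{-1}),
\end{gather*}
where we have used $|\chi_*(x)-\chi_*(x')|\lesssim|x-x'|/R$. By the Cauchy--Schwarz and
Hardy inequalities, $\int_S|x-x'|^{-1}\rho(x')dx'\leq4A\sqrt{m_*}$. Using
$\Pi\geq-C|u|^4$ and \eqref{Hardy}, we obtain for small $m_*$
$$W'\geq16\pi\int\chi_*^2|u|^4-CR^{-1}\NN.$$
In case (i), $|W|\lesssim\NN$, and we conclude by multiplying by $\omega$ and integrating
by parts. In case (ii), $W$ is bounded and we integrate in time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:small}]
Let $\kappa=\min(1,\sqrt{m_*}/(2A))$. By \eqref{speed},
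$\|u(t)\|^2_{L^2(\Omega^{2R})}\leq4m_*$ for all $t\in I$. In case (B), we cover $\Omega$
by balls $B(x_i,R/2)$ with $x_i\in\Omega$, such that the balls $B(x_i,2R)$ have bounded
overlap, and we sum the estimates of Lemma \ref{L:interaction} (i). We now assume (A), and
let $\eps=\eps(4m_*)$.

\emph{Step 1. A first bound.}
For $0\leq\alpha\leq1$, let
$$N(\alpha)=\int_I\|u\|^a_{L^b(\Omega^{(1+\alpha)R})}\,dt,$$
which is a bounded function of $\alpha$. Let $0\leq\alpha<\beta\leq1$. Choose a smooth
$\psi$ with values in $[0,1]$, equal to $1$ on $\Omega^{(1+\alpha)R}$ and to $0$ outside
$\Omega^{(1+\beta)R}$, with $|\nabla^k\psi|\lesssim((\beta-\alpha)R)^{-k}$ for $k=1,2$.
Then
\begin{equation}\label{eq_psi}
(i\partial_t+\Delta)(\psi u)=\psi g(u)+f,\qquad f=2\nabla\psi\cdot\nabla u+u\Delta\psi,
\end{equation}
and $\|f\|_{L^1(I,L^2)}\lesssim(\beta-\alpha)^{-2}$. By Lemma \ref{L:Holder},
$\int_I\|\psi g(u)\|_{L^{b'}}^{a'}\leq\eps^{a'}N(\beta)$. We can thus divide $I$ into at
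most $1+\eps^{a'}N(\beta)$ intervals $I_i$ with $\|\psi g(u)\|_{L^{a'}(I_i,L^{b'})}\leq1$.
By the Strichartz estimates and the bound $\|u(t)\|_{L^2}\leq A$,
$$\|\psi u\|_{L^a(I_i,L^b)}\lesssim1+\|f\|_{L^1(I_i,L^2)}.$$
Summing the $a$-th powers,
$$N(\alpha)\leq C\eps^{a'}N(\beta)+C(\beta-\alpha)^{-2a}.$$
If $m_*$ is small, $C\eps^{a'}\leq2^{-2a-1}$. Iterating along the sequence
$\alpha_n=1-2^{-n}$, we deduce $N(0)\lesssim1$.

\emph{Step 2. End of the proof.}
We use \eqref{eq_psi} again, with $\psi=1$ on $\Omega$ and $\psi=0$ outside $\Omega^R$.
By Lemma \ref{L:Holder} and Step 1,
$$\|\psi g(u)\|_{L^{a'}(I,L^{b'})}\leq\eps N(0)^{\frac{a-2}a}\|\psi u\|_{L^a(I,L^b)},$$
so that this term is absorbed in the Strichartz estimate if $m_*$ is small. Let
$E=|I|^{-1}\int_I\|u\|^2_{H^1(\Omega^{R})}$. We have $\|f\|^2_{L^1(I,L^2)}\lesssim E$, and
$\|\psi u(t)\|^2_{L^2}\leq E$ for some $t\in I$. Hence
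$\|\psi u\|^2_{L^a(I,L^b)}\lesssim E$. By Lemma \ref{L:Holder},
$\int_I\int_\Omega|\Pi(u)|\lesssim E^{a/2}\lesssim E$.
\end{proof}

\section{Convergence of the velocity distribution}\label{S:velocity}
In this section we prove the two following results.

\begin{proposition}\label{P:mu}
There exists a finite positive measure $\mu$ on $\R^d$ such that
$\int\psi\,d\mu_t\to\int\psi\,d\mu$ as $t\to\infty$, for all bounded continuous $\psi$.
\end{proposition}

We denote by $\VV=\{v_1,\ldots,v_J\}$ the finite set of the $v\in\R^d$ such that
$\mu(\{v\})\geq m_*$, and we let $m_j=\mu(\{v_j\})$.

\begin{proposition}\label{P:propagation}
For every compact set $K\subset\R^d\setminus\VV$,
$$\int_1^\infty\|\LL u(t)\|^2_{L^2(tK)}\frac{dt}t<\infty.$$
\end{proposition}

\subsection{Selection of a wall}
We fix a smooth convex function $\theta$ with $\theta(s)=0$ for $s\leq-1$, $\theta(s)=s$
for $s\geq1$, and $\theta''>0$ on $(-1,1)$. We let $\theta_h(s)=h\theta(s/h)$, so that
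$s_+\leq\theta_h(s)\leq s_++\frac h2$ and $0\leq\theta_h'\leq1$.

\begin{lemma}\label{L:select}
Let $\nu$ be a positive measure on $\R$ with $\nu(\R)\leq A^2$. Let $h,\Lambda>0$,
$c_0\in\R$, and
$$H(c)=\int\big(\theta_h(s-c)-\theta_h(s)\big)\,d\nu(s).$$
The function $c\mapsto H(c)-\Lambda(c-c_0)^2$ has a maximum, which lies between $H(c_0)$
and $H(c_0)+\frac{A^4}{4\Lambda}$. At any point $c$ where it is attained,
$$2\Lambda(c-c_0)=H'(c),\qquad|c-c_0|\leq\frac{A^2}{2\Lambda},\qquad
\nu([c-6h,c+6h])\leq128\Lambda h.$$
\end{lemma}
\begin{proof}
Since $H$ is $C^1$ and $|H'|\leq A^2$, only the last inequality needs a proof. By
maximality,
$$H(c+8h)+H(c-8h)-2H(c)\leq128\Lambda h^2.$$
The function $\theta_h(s+8h)+\theta_h(s-8h)-2\theta_h(s)$ is nonnegative by convexity. For
$|s|\leq6h$, it is at least $s+8h-2s_+-h\geq h$. The inequality follows.
\end{proof}

Let $e$ be a unit vector and $h\in(0,1]$. We denote by $W_c$ the function $W_\Psi$ for
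$\Psi=t\theta_h(e\cdot x/t-c)$. By \eqref{W_hom}, $|W_c(t)|\lesssim1+|c|$.

\begin{lemma}\label{L:wall}
Let $B>0$, let $\gamma>0$ be small enough (depending on $h$ and $B$), and
$t_k=(1+\gamma)^k$. If $|c|\leq B$, $ht_k\geq1$ and
$\mu_{t_k}(\{|e\cdot y-c|\leq5h\})\leq m_*$, then
$$\int\omega_kW_c'\,dt\geq\int\frac{\omega_k}t\int\theta_h''\Big(\frac{e\cdot x}t-c\Big)
|e\cdot\LL u|^2\,dx\,dt-\frac{C_h}{t_k}.$$
\end{lemma}
\begin{proof}
Let $I=[t_{k-1},t_{k+1}]$, $R=ht_k$ and $\Omega=\{|e\cdot x-ct_k|\leq2R\}$. Assume
$\gamma(h+B)\leq h$ and $2\gamma\leq\kappa h$. Then $|I|\leq\kappa R$,
$|\omega_k'|\leq3/|I|$, and for $t\in I$ the function $\theta_h''(e\cdot x/t-c)$ is
supported in $\Omega$. The mass of $u(t_k)$ in $\Omega^{3R}$ is at most $m_*$. By
Proposition \ref{P:small}, $\int\omega_k\int_\Omega\Pi_-(u)\lesssim1$. We conclude with
\eqref{virial_hom}.
\end{proof}

\subsection{Existence of the limit and propagation estimate}
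\begin{proof}[Proof of Proposition \ref{P:mu}]
Fix a unit vector $e$, and let $\nu_t$ be the image of $\mu_t$ by $y\mapsto e\cdot y$. Let
$\Lambda\geq1$, $h=m_*/(128\Lambda)$, and let $H_t$ be the function of Lemma
\ref{L:select} for the measure $\nu_t$.

\emph{Step 1. An almost convex function.}
Fix $c_0\in\R$. For $t\geq1$, let
$$I_c(t)=tH_t(c)+\int_1^tW_0(s)\,ds,\qquad
F(t)=\max_{c\in\R}\Big(I_c(t)-\Lambda t(c-c_0)^2\Big).$$
Since $tH_t(c)$ is the integral of $\rho$ against a bounded weight, its derivative is
$W_c-W_0$. Thus $I_c'=W_c$. By Lemma \ref{L:select}, the maximum can be restricted to
$|c|\leq B:=|c_0|+A^2$, so that $F$ is Lipschitz on $[1,\infty)$.

Let $\gamma$ and $t_k$ be as in Lemma \ref{L:wall}, and let $c_k$ be a maximizer at time
$t_k$. By Lemma \ref{L:select} and the choice of $h$,
$\nu_{t_k}([c_k-6h,c_k+6h])\leq m_*$. By \eqref{hat} and Lemma \ref{L:wall}, for large $k$,
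$$D_kF-D_{k-1}F\geq\int\omega_kW_{c_k}'\,dt\geq-\frac{C_h}{t_k}.$$
The sequence $(D_kF)_k$ is bounded and $\sum1/t_k<\infty$. Hence $D_kF$ converges, and so
does $F(t_k)/t_k$. For $t\in[t_k,t_{k+1}]$ we have $|F(t)/t-F(t_k)/t_k|\leq C\gamma$, with
$C$ independent of $\gamma$. Since $\gamma$ is arbitrarily small, $F(t)/t$ has a limit as
$t\to\infty$.

\emph{Step 2. Conclusion.}
By Lemma \ref{L:select},
$$0\leq\frac{F(t)}t-H_t(c_0)-\frac1t\int_1^tW_0\leq\frac{A^4}{4\Lambda}.$$
We subtract the same inequality with $0$ in place of $c_0$, and use $H_t(0)=0$. This gives
$\limsup_tH_t(c_0)-\liminf_tH_t(c_0)\leq\frac{A^4}{2\Lambda}$. Moreover, $H_t(c_0)$
differs from
\begin{equation}\label{hinge}
\int\big((s-c_0)_+-s_+\big)\,d\nu_t(s)
\end{equation}
by at most $hA^2$. Letting $\Lambda\to\infty$, we see that \eqref{hinge} converges as
$t\to\infty$, for every $c_0$ and $e$.

By \eqref{tight}, every sequence of times going to infinity has a subsequence along which
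$\mu_t$ converges against bounded continuous functions. The second derivative of
\eqref{hinge} in $c_0$ is the measure itself. Thus two limit points have the same image by
every map $y\mapsto e\cdot y$. They have the same Fourier transform, and are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:propagation}]
It is sufficient to treat a neighborhood of a point $v\notin\VV$. By Fubini's theorem, for
almost every unit vector $e$, the hyperplane $\{e\cdot(y-v)=0\}$ has measure
$\mu(\{v\})<m_*$. For such an $e$ and small $h$,
$\mu(\{|e\cdot(y-v)|\leq5h\})<m_*$. This set is closed, so the same bound holds for
$\mu_t$ if $t$ is large. We apply Lemma \ref{L:wall} with $c=e\cdot v$ and sum over $k$.
Since $W_c$ is bounded and $\sum_k\omega_k=1$,
$$\int_1^\infty\int\theta_h''\Big(e\cdot\Big(\frac xt-v\Big)\Big)|e\cdot\LL u|^2\,dx\,
\frac{dt}t<\infty.$$
We conclude by using $d$ linearly independent vectors $e$.
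\end{proof}

For the linear equation, \eqref{virial_hom} holds with $\Pi=0$. Taking
$\psi(y)=\sum_k\theta_h(y_k)$ with $h$ large, we obtain, for any bounded set $K$,
\begin{equation}\label{prop_free}
\int_1^\infty\|\LL e^{it\Delta}\phi\|^2_{L^2(tK)}\frac{dt}t\lesssim_K\|\phi\|^2_{H^1}.
\end{equation}

\section{Scattering away from the heavy atoms}\label{S:cones}
The goal of this section is the following result.

\begin{proposition}\label{P:cones}
There exists $u_+\in H^1$ such that $e^{-it\Delta}u(t)\rightharpoonup u_+$ in $H^1$ and,
for all $\delta>0$,
$$\lim_{t\to\infty}\big\|u(t)-e^{it\Delta}u_+\big\|_{L^2(\{\dist(x/t,\VV)\geq\delta\})}=0.$$
\end{proposition}

We fix $v\notin\VV$ and a ball $B_0=B(v,r_0)$, $r_0\leq1$, with
$\mu(\overline{B_0})<m_*$. Let $T_0\geq1$ be a power of $2$ such that $\mu_t(B_0)\leq m_*$
for $t\geq T_0$. We denote $\Delta_n=[2^n,2^{n+1}]$ and
$$\ell(t)=\|\LL u(t)\|_{L^2(tB_0)}+\frac1t,\qquad
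\ell_n^2=\int_{\Delta_n}\ell(t)^2\frac{dt}t.$$
By Proposition \ref{P:propagation}, $\sum_{n\geq0}\ell_n^2<\infty$. This is not sufficient
to apply Duhamel's formula to a spatial truncation of $u$, which would require
$\sum\ell_n<\infty$. We will therefore also localize in frequency.

\subsection{Phase space cutoffs}
Let $\zeta\in\R^d$ and $r>0$ be such that $B(\zeta,17r)\subset B_0$. For $s\geq1$ we let
$$\chi_s(y)=\chi\Big(\frac{y-\zeta}{sr}\Big),\quad X_s=\chi_s(x/t),\quad
Q_s=\chi_s(-2i\nabla),\quad\CC_s=tB(\zeta,sr).$$
The notations $\lesssim_r$ and $O_r$ allow constants of the form $C'r^{-k}$. Here $k$
depends only on $d$ and $g$, and $C'$ may depend on $u$ and $B_0$, but not on $\zeta$, $r$
or on the time.

\begin{lemma}\label{L:cutoffs}
Let $t\geq1$, $s\in\{2,4\}$ and $1\leq q\leq\tilde q<\infty$. Then
\begin{gather}
\label{QX}
\|(Q_s-X_s)f\|_{L^2(\CC_{16})}+\|\LL Q_sf\|_{L^2(\CC_{16})}
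\lesssim_r\|\LL f\|_{L^2(\CC_{17})}+t^{-1}\|f\|_{H^1},\\
\label{local}
\|Q_sf\|_{L^{\tilde q}(\CC_{16})}\leq C\|f\|_{L^q(\CC_{17})}+O_r(t^{-2})\|f\|_{L^q},\\
\label{comm}
\big\|[Q_s,\psi(x/t)]f\big\|_{L^2}\lesssim_rt^{-1}\|\nabla\psi\|_{L^\infty}\|f\|_{L^2},
\end{gather}
where $C$ depends only on $d$.
\end{lemma}
\begin{proof}
Write $\chi_s(y)=\int K(z)e^{iz\cdot y}dz$, so that $|K(z)|=(sr)^dK_0(srz)$ for a fixed,
bounded and rapidly decreasing function $K_0$. Then
$$Q_sf(x)=\int K(z)f(x+2z)\,dz,\qquad X_sf(x)=\int K(z)e^{iz\cdot x/t}f(x)\,dz.$$
The bound \eqref{comm} follows. In \eqref{QX} and \eqref{local}, the region $2|z|>rt$
contributes $O_r(t^{-2})\|f\|_{H^1}$ and $O_r(t^{-2})\|f\|_{L^q}$ respectively. If
$2|z|\leq rt$ and $x\in\CC_{16}$, the segment from $x$ to $x+2z$ lies in $\CC_{17}$. We
obtain \eqref{local} by Young's inequality, since $r\leq1$. For \eqref{QX} we use the
identities
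\begin{gather*}
\LL\big(f(\cdot+2z)\big)=\Big(\LL f+\frac{2z}tf\Big)(\cdot+2z),\\
\frac d{d\tau}\Big(e^{-i\tau z\cdot x/t}f(x+2\tau z)\Big)
=ie^{-i\tau z\cdot x/t}\Big(z\cdot\LL f+\frac{2\tau|z|^2}tf\Big)(x+2\tau z),
\end{gather*}
the second one being integrated over $\tau\in[0,1]$.
\end{proof}

We define
$$u^\flat=X_8Q_2u,\qquad u^\sharp=X_1(1-Q_2)u,$$
so that $u=u^\flat+u^\sharp$ on $\CC_1$.

\begin{lemma}\label{L:equations}
One has
$$(i\partial_t+\Delta)u^\sharp=X_1(1-Q_2)g(u)+f^\sharp,\qquad
(i\partial_t+\Delta)u^\flat=X_8Q_2\,g(u)+f^\flat,$$
where $\|u^\sharp(t)\|_{L^2}+t\|f^\sharp(t)\|_{L^2}\lesssim_r\ell(t)$. Furthermore, if
$(a,b)$ is admissible with $a>2$ and $I=[t_1,t_2]\subset[T_0,\infty)$,
\begin{equation}\label{Kato}
\Big\|\int_{t_1}^te^{i(t-s)\Delta}f^\flat(s)\,ds\Big\|_{L^\infty(I,L^2)\cap L^a(I,L^b)}
\lesssim_r\Big(\int_I\ell^2\frac{dt}t\Big)^{\frac12}+\int_I\frac{dt}{t^2}.
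\end{equation}
\end{lemma}
\begin{proof}
We have
$$[i\partial_t+\Delta,X_s]=\frac it(\nabla\chi_s)(x/t)\cdot\LL+t^{-2}(\Delta\chi_s)(x/t).$$
Since $X_1X_2=X_1$, we can write $u^\sharp=X_1(X_2-Q_2)u$. The bounds on $u^\sharp$ and
$f^\sharp$ then follow from \eqref{QX}.

Let $F=it^{-1/2}(\nabla\chi_8)(x/t)\cdot\LL Q_2u$, so that $f^\flat=t^{-1/2}F+O_r(t^{-2})$
in $L^2$. The function $F(t)$ vanishes outside $E_t=\CC_{16}\setminus\CC_8$, and
$\|F(t)\|^2_{L^2}\lesssim_r\ell^2/t$ by \eqref{QX}. Moreover $t^{1/2}F$ is a sum of terms
of the form $\psi(x/t)Q_2f$, with $\psi\in C_0^\infty$ and $f$ equal to $u$ or
$\partial_ku$. Since $Q_4Q_2=Q_2$, \eqref{comm} yields
\begin{equation}\label{fflat}
f^\flat=t^{-1/2}Q_4\big(\mathbf 1_{E_t}F\big)+O_r(t^{-2})\quad\text{in }L^2.
\end{equation}

Let $\phi\in L^2$. We have $Q_4=Q_4Q_8$, and $X_4=0$ on $E_t$. Thus
$Q_4e^{it\Delta}\phi=(Q_4-X_4)e^{it\Delta}Q_8\phi$ on $E_t$. By \eqref{QX} and
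\eqref{prop_free},
$$\int_1^\infty\|Q_4e^{it\Delta}\phi\|^2_{L^2(E_t)}\frac{dt}t
\lesssim_r\|Q_8\phi\|^2_{H^1}\lesssim_r\|\phi\|^2_{L^2}.$$
By duality, the map $F\mapsto\int e^{-is\Delta}s^{-1/2}Q_4(\mathbf 1_{E_s}F(s))\,ds$ is
bounded from $L^2([1,\infty)\times\R^d)$ to $L^2(\R^d)$, with norm $O_r(1)$. Together with
\eqref{fflat}, this gives the $L^\infty L^2$ bound in \eqref{Kato}. The $L^aL^b$ bound
follows from the Strichartz estimates and the Christ--Kiselev lemma.
\end{proof}

\subsection{A global bound in a cone}
In case (A), we let $(a,b)$ be as in Lemma \ref{L:Holder} and $q=b'$. In case (B), we let
$(a,b)=(2,6)$ and $q=1$. In both cases $g(u)$ is bounded in $L^q(\R^d)$.

\begin{lemma}\label{L:global}
If $m_*$ is small enough, depending only on $d,g,A$, then
$$\int_{T_0}^\infty\|g(u)\|^{a'}_{L^q(tB(v,r_0/34))}\,dt<\infty.$$
\end{lemma}
\begin{proof}
In case (B), for any set $S$,
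$$\|g(u)\|_{L^1(S)}\lesssim\|u\|^2_{L^4(S)}\big(\|u\|_{L^2}+\|u\|^3_{L^6}\big),$$
and the result follows from Lemma \ref{L:interaction} (ii). We now assume (A), and let
$\eps=\eps(m_*)$. Let $T_1>T_0$ be a power of $2$. For $B\subset B_0$ and an interval $I$,
define
$$N(B)=\int_{T_0}^{T_1}\|u\|^a_{L^b(tB)}\,dt,\qquad
\Gamma(I)=\int_I\|g(u)\|^{a'}_{L^{b'}(\CC_{17})}\,dt.$$
By Lemma \ref{L:Holder}, $\Gamma:=\Gamma([T_0,T_1])\leq\eps^{a'}N(B(\zeta,17r))$. By
\eqref{local}, the $L^{b'}$ norms of $X_8Q_2g(u)$ and $X_1(1-Q_2)g(u)$ are at most
$C\|g(u)\|_{L^{b'}(\CC_{17})}+O_r(t^{-2})$. In this proof $C$ depends only on $d,g,A$, and
no constant depends on $T_1$.

\emph{Step 1. Bound of $u^\flat$.}
Divide $[T_0,T_1]$ into at most $1+\Gamma$ intervals $I_i$ with $\Gamma(I_i)\leq1$. By the
Strichartz estimates, the bound $\|u^\flat(t)\|_{L^2}\leq A$ and \eqref{Kato},
$$\|u^\flat\|_{L^a(I_i,L^b)}\leq C+O_r\bigg(\Big(\int_{I_i}\ell^2\frac{dt}t\Big)^{\frac12}
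+\|t^{-2}\|_{L^1(I_i)}+\|t^{-2}\|_{L^{a'}(I_i)}\bigg).$$
Since $a>2>a'$, we deduce $\|u^\flat\|^a_{L^a([T_0,T_1],L^b)}\leq C\Gamma+O_r(1)$.

\emph{Step 2. Bound of $u^\sharp$.}
Let $\Delta_n\subset[T_0,T_1]$. By Lemma \ref{L:equations},
$\|f^\sharp\|_{L^1(\Delta_n,L^2)}\lesssim_r\ell_n$, and
$\|u^\sharp(t)\|_{L^2}\lesssim_r\ell_n$ for some $t\in\Delta_n$. Note also that
$\|t^{-2}\|_{L^{a'}(\Delta_n)}\lesssim\ell_n$. If $\Gamma(\Delta_n)\leq1$, the Strichartz
estimates give
$$\|u^\sharp\|^a_{L^a(\Delta_n,L^b)}\leq C\Gamma(\Delta_n)^{\frac a{a'}}+O_r(\ell_n^a)
\leq C\Gamma(\Delta_n)+O_r(\ell_n^a).$$
If $\Gamma(\Delta_n)>1$, we divide $\Delta_n$ into at most $2\Gamma(\Delta_n)$ intervals
and argue as in Step 1, which gives the same final bound. Summing over $n$, we obtain
$\|u^\sharp\|^a_{L^a([T_0,T_1],L^b)}\leq C\Gamma+O_r(1)$.

\emph{Step 3. Absorption.}
We have proved
$$N(B(\zeta,r))\leq C\eps^{a'}N(B(\zeta,17r))+C'r^{-k}.$$
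We conclude by a covering argument of Simon \cite{Si}. Let $S$ be the supremum of
$r^kN(B(\zeta,r))$ over all $\zeta$, $r$ such that $B(\zeta,34r)\subset B_0$. It is finite
since $T_1$ is. The ball $B(\zeta,17r)$ is covered by $n_d$ balls $B(\zeta',r/2)$ with
$\zeta'\in B(\zeta,17r)$, where $n_d$ depends only on $d$. These balls compete in the
definition of $S$, because $B(\zeta',17r)\subset B_0$. Since $a<b$, $N$ is subadditive.
Hence
$$S\leq C\eps^{a'}n_d2^kS+C'.$$
If $m_*$ is small, $S\leq2C'$. We let $T_1\to\infty$ and use Lemma \ref{L:Holder}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cones}]
We take $\zeta=v$ and $17r=r_0/34$. By Lemma \ref{L:global} and \eqref{local},
$$X_8Q_2g(u)\in L^{a'}([T_0,\infty),L^{b'}),\qquad
X_1(1-Q_2)g(u)\in L^{a'}([T_0,\infty),L^q).$$
By the Strichartz estimates and \eqref{Kato}, $e^{-it\Delta}u^\flat(t)$ has a limit
$\varphi$ in $L^2$.

Let $\lambda\geq1$ and $S_\lambda=\chi(-i\nabla/\lambda)$, which maps $L^q$ to $L^{b'}$.
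By the Strichartz estimates on $\Delta_n$, as in Step 2 above,
$\sup_{\Delta_n}\|S_\lambda u^\sharp\|_{L^2}\to0$ as $n\to\infty$. Since $u^\sharp$ is
bounded in $H^1$, letting $\lambda\to\infty$ gives $\|u^\sharp(t)\|_{L^2}\to0$. By
\eqref{free}, for any real $\psi\in C_0^\infty(B(v,r))$,
\begin{equation}\label{local_scatt}
\psi(x/t)u(t)=e^{it\Delta}\psi(-2i\nabla)\varphi+o(1)\quad\text{in }L^2.
\end{equation}

Let $u_+$ be a weak limit point of $e^{-it\Delta}u(t)$ in $H^1$. Pairing
\eqref{local_scatt} with $e^{it\Delta}\phi$, $\phi\in L^2$, and using \eqref{free}, we
obtain $\psi(-2i\nabla)u_+=\psi(-2i\nabla)\varphi$. As $v\notin\VV$ is arbitrary, this
determines $\widehat{u_+}$ outside a finite set. The limit point is thus unique. By
\eqref{local_scatt} and \eqref{free}, $\psi(x/t)(u(t)-e^{it\Delta}u_+)\to0$ in $L^2$. This
proves the desired convergence on $tK$, for any compact set $K\subset\R^d\setminus\VV$.
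The region $|x|\geq Vt$ is handled by \eqref{tight} and \eqref{free}, letting
$V\to\infty$.
\end{proof}

\section{The decomposition}\label{S:decomp}
In this section we prove Theorem \ref{T:main} and the first part of Theorem
\ref{T:structure}. Let $u_L(t)=e^{it\Delta}u_+$. By \eqref{free}, the velocity
distribution of $u_L$ converges to an absolutely continuous measure $\mu_+$ of total mass
$M(u_+)$. By Proposition \ref{P:cones}, $\mu=\mu_+$ on $\R^d\setminus\VV$. Hence
$$\mu=\mu_++\sum_{j=1}^Jm_j\delta_{v_j},\qquad M(u)=M(u_+)+\sum_{j=1}^Jm_j.$$
If $J=0$, Theorem \ref{T:main} follows from Proposition \ref{P:cones} and interpolation.
We assume $J\geq1$, and fix $\delta_0\in(0,1)$ smaller than a quarter of the distance
between any two points of $\VV$. For $0<\delta\leq\delta_0$, let
$$\EE_\delta(t)=\int_{\delta\leq\dist(x/t,\VV)\leq2\delta_0}
|\LL u|^2+|u|^{p_1+2}+|u|^{p_0+2}\,dx.$$
By Proposition \ref{P:propagation} and \eqref{GN},
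$\int_1^\infty\EE_\delta\frac{dt}t<\infty$. We let $\delta(t)=2^{-n}\delta_0$ on
$[\tau_n,\tau_{n+1})$, where $\tau_0=1$ and the sequence $(\tau_n)$ increases so fast that
$t\delta(t)\to\infty$ and
\begin{equation}\label{delta}
\lim_{t\to\infty}\|u-u_L\|_{L^2(\{\dist(x/t,\VV)\geq\delta(t)\})}=0,\qquad
\int_1^\infty\EE_{\delta(t)}(t)\frac{dt}t<\infty.
\end{equation}
We define $w_j$ by \eqref{def_w}. By \eqref{delta}, and since $\mu_+$ has no atom,
\begin{equation}\label{annulus}
\lim_{\delta\to0}\,\limsup_{t\to\infty}
\|u(t)\|_{L^2(\{\delta(t)\leq|x/t-v_j|\leq2\delta\})}=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\chi^j=\chi((x/t-v_j)/\delta(t))$. The $j$-th term of the sum in \eqref{decomp} is
$\chi^ju$, and therefore
$$\RR=\Big(1-\sum_j\chi^j\Big)(u-u_L)-\sum_j\chi^ju_L.$$
Both terms go to $0$ in $L^2$, by \eqref{delta} and because $\mu_+$ has no atom. Since$\RR$ is bounded in $H^1$, it goes to $0$ in $H^\sigma$ for $\sigma<1$. By Proposition
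\ref{P:mu} and \eqref{annulus}, $M(w_j(t))\to\mu(\{v_j\})=m_j$.

It remains to treat the momentum. Since $|\LL u^v|(t,x)=|\LL u|(t,x+vt)$, we can replace
$u$ by $u^{v_j}$ and assume $v_j=0$. Let $0<\delta<\delta_0$ and
$\Psi=t\psi(x/t)$, where $\psi(y)=y_k\chi(y/\delta)$. The Hessian of $\psi$ is supported
in $\delta\leq|y|\leq2\delta$. By \eqref{virial_hom}, $W_\Psi'$ is integrable on
$[1,\infty)$, so that $W_\Psi$ has a limit. Since $W_\Psi$ is the derivative of
$t\int\psi\,d\mu_t$, this limit is $\int\psi\,d\mu=O(\delta)$. By \eqref{W_hom},
$$\limsup_{t\to\infty}\Big|\int(\nabla\psi)(x/t)\cdot\jj\,dx\Big|\lesssim\delta.$$
On the other hand, $2P_k(w_j)=\int(\chi^j)^2\jj_k$. For large $t$, the difference between
$(\nabla\psi)(x/t)$ and $(\chi^j)^2$ times the $k$-th basis vector is bounded
independently of $\delta$, and supported in $\delta(t)\leq|x|/t\leq2\delta$. Letting
$\delta\to0$ and using \eqref{annulus}, we obtain $P(w_j(t))\to0$.
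\end{proof}

\begin{proof}[Proof of Theorem \ref{T:structure} {\rm(i)}]
We assume again $v_j=0$. Let $0<\delta<\delta_0$ and $\Psi=t\psi(x/t)$, where now
$\psi(y)=\frac12|y|^2\chi(y/\delta)$. By \eqref{W_hom}, $|W_\Psi|\lesssim\delta$.
Integrating by parts,
$$\Big|\frac1T\int_1^TtW_\Psi'\,dt\Big|\lesssim\delta.$$
On the region $|x|\leq2t\delta(t)$ we have
$\big||\LL u|^2-4|\nabla u|^2\big|\lesssim\delta(t)(|u|^2+|\nabla u|^2)$. Thus, by
\eqref{virial_hom} and since $t\delta(t)\to\infty$,
$$tW_\Psi'=4\Phi(w_j(t))+O\big(\EE_{\delta(t)}(t)\big)+o(1),\qquad t\to\infty.$$
By \eqref{delta}, $\frac1T\int_1^T\EE_{\delta(t)}(t)\,dt\to0$. We conclude by letting
$T\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Localization of the kinetic energy}\label{S:morawetz}
In this section we prove a Morawetz estimate outside of a bounded number of moving balls.
It holds for any solution that satisfies \eqref{bound}, and uses the selection of walls at
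a fixed scale.

\begin{proposition}\label{P:morawetz}
There exist $L$ and $C$, depending only on $d,g,A$, with the following property. For all
$R\geq1$, there exist sets $Z(t)\subset\R^d$ of at most $L$ points, piecewise constant in
$t$, such that for all $T>0$ and $B\geq R$,
$$\int_0^T\int_{|x|\leq B,\ \dist(x,Z(t))\geq CR}|\nabla u|^2\,dx\,dt
\leq C\Big(B+\frac TR\Big).$$
\end{proposition}
\begin{proof}
Let $\Lambda=m_*/(128R)$, $L_0=64A^2/m_*$, $\tau=\kappa R/2$ and $t_k=k\tau$. In the first
two steps we fix a unit vector $e$, and denote by $\nu_t$ the image of $\rho(t)dx$ by
$x\mapsto e\cdot x$.

\emph{Step 1. Estimate for one wall.}
Let $H_t$ be the function of Lemma \ref{L:select} for the measure $\nu_t$ and $h=R$. We
now denote by $W_c$ the function $W_\Psi$ for $\Psi=\theta_R(e\cdot x-c)$, so that
$|W_c|\leq2A^2$. For $c_0\in\R$, let
$$F(t)=\max_{c\in\R}\Big(H_t(c)+\int_0^tW_0(s)\,ds-\Lambda(c-c_0)^2\Big).$$
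For fixed $c$, the time derivative of the expression in parentheses is $W_c$. Hence
$|D_kF|\leq2A^2$. Let $c_k(c_0)$ be the smallest maximizer at time $t_k$. By Lemma
\ref{L:select}, $|c_k(c_0)-c_0|\leq L_0R$, and Proposition \ref{P:small} applies on
$[t_{k-1},t_{k+1}]$ to $\Omega=\{|e\cdot x-c_k(c_0)|\leq R\}$. By \eqref{hat} and
\eqref{virial}, for $k\geq1$,
\begin{multline*}
4\int\omega_k\int\theta_R''\big(e\cdot x-c_k(c_0)\big)|e\cdot\nabla u|^2\,dx\,dt\\
\leq D_kF-D_{k-1}F+\frac C{R^2}\int_{t_{k-1}}^{t_{k+1}}
\|u\|^2_{H^1(\{|e\cdot x-c_0|\leq(L_0+4)R\})}\,dt.
\end{multline*}
We sum over $1\leq k\leq n:=\lceil T/\tau\rceil$ and integrate over
$|c_0|\leq B+(L_0+1)R$. This yields
\begin{equation}\label{sum_walls}
\sum_{k=1}^n\int\omega_k\int\Theta_k(e\cdot x)\,|e\cdot\nabla u|^2\,dx\,dt
\lesssim B+\frac TR,
\end{equation}
where $\Theta_k(s)=\int_{|c_0|\leq B+(L_0+1)R}\theta_R''(s-c_k(c_0))\,dc_0$.

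\emph{Step 2. Lower bound on the weight.}
Let $L_1=2L_0+2$ and
$$S_k(e)=\Big\{s\in\R:\ \nu_{t_k}([s-L_1R,s+L_1R])>\frac{m_*}{256}\Big\}.$$
Considering a maximal subset of $S_k(e)$ with mutual distances larger than $2L_1R$, we see
that $S_k(e)$ is covered by at most $256A^2/m_*$ intervals of length $4L_1R$. We claim
that
\begin{equation}\label{weight}
|s|\leq B\text{ and }s\notin S_k(e)\quad\Longrightarrow\quad\Theta_k(s)\gtrsim1.
\end{equation}
Let $H=H_{t_k}$ and $s_0=s-H'(s)/(2\Lambda)$, so that $|s_0-s|\leq L_0R$. Let
$|c_0-s_0|\leq R/4$ and $c=c_k(c_0)$. Then $|c-s|\leq(2L_0+1)R$, and since
$s\notin S_k(e)$,
$$|H'(c)-H'(s)|\leq\nu_{t_k}([s-L_1R,s+L_1R])\leq\frac{m_*}{256}.$$
Using $2\Lambda(c-c_0)=H'(c)$, we obtain
$$|c-s|\leq|c_0-s_0|+\frac{|H'(c)-H'(s)|}{2\Lambda}\leq\frac R2.$$
Thus $\theta_R''(s-c_k(c_0))\gtrsim1/R$ for all $c_0$ in an interval of length $R/2$,
which is included in the domain of integration. This proves \eqref{weight}.

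\emph{Step 3. End of the proof.}
Fix unit vectors $e_1,\ldots,e_{2d-1}$, any $d$ of which are linearly independent. The set
of the points $x$ such that $e_i\cdot x\in S_k(e_i)$ for at least $d$ indices $i$ is
covered by at most $L$ open balls of radius $CR$. We let $Z(t)$ be the set of their
centers for $t\in[t_k-\frac\tau2,t_k+\frac\tau2)$. On this interval $\omega_k\geq\frac12$.
If $\dist(x,Z(t))\geq CR$, then $e_i\cdot x\notin S_k(e_i)$ for at least $d$ indices. If
furthermore $|x|\leq B$, we deduce from \eqref{weight}
$$|\nabla u(t,x)|^2\lesssim\sum_i\Theta_k^i(e_i\cdot x)\,|e_i\cdot\nabla u(t,x)|^2,$$
where $\Theta_k^i$ is the weight associated to $e_i$. We conclude with \eqref{sum_walls}.
The remaining interval $[0,\tau/2)$ contributes $O(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:structure} {\rm(ii)}]
By \eqref{tight}, $|v_j|\leq4A/\sqrt{m_*}$. Thus $u^{v_j}$ is bounded in $H^1$ by a
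constant that depends only on $d,g,A$. The estimate is trivial for bounded $R$. For large
$R$, we apply Proposition \ref{P:morawetz} to $u^{v_j}$, with $R/C$ in place of $R$ and
$$B=\sup_{1\leq t\leq T}2t\delta(t)=o(T).$$
For $1\leq t\leq T$, the function $w_j(t)$ is supported in $|x|\leq B$ and
$$|\nabla w_j|\leq|\nabla u^{v_j}|+\frac C{t\delta(t)}|u^{v_j}|.$$
Since $t\delta(t)\to\infty$, the result follows.
\end{proof}

\end{document}
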